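\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{{\mathbb R}}
\newcommand{\B}{{\mathcal B}}
\newcommand{\F}{{\mathcal F}}
\newcommand{\T}{{\mathcal T}}
\newcommand{\Sch}{{\mathcal S}}
\newcommand{\CC}{{\mathfrak C}}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[Theorem]{Remark}

\begin{document}
\title[Many-body Schr\"odinger with critical potentials]{Time decay of scaling invariant many-body Schr\"odinger equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the sharp $L^1-L^\infty$ time-decay estimate for any number of particles in $\R^d$, $d\geq3$, with arbitrary masses and repulsive inverse-square interactions of arbitrary size. For general scaling invariant many-body potentials, the estimate holds if the spherical hamiltonian of every cluster is positive definite, and fails if one of them has a negative eigenvalue.
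\end{abstract}
\maketitle

\section{Introduction}

We study the Schr\"odinger equation of $N$ particles in $\R^d$ with inverse-square interactions,
\begin{equation}\label{eq:nbody}
iu_t=-\sum_{j=1}^N\frac1{2m_j}\Delta_{x_j}u+\sum_{i<j}\frac{a_{ij}}{|x_i-x_j|^2}\,u,
\end{equation}
where $d\geq3$, $m_j>0$ and $a_{ij}\in\R$. We treat it as a special case of
\begin{equation}\label{eq:H}
iu_t=Hu,\qquad H=-\Delta+V,\qquad V=\sum_\alpha V_\alpha,\qquad
V_\alpha(x)=\frac{a_\alpha\big(x^\alpha/|x^\alpha|\big)}{|x^\alpha|^2}.
\end{equation}
Here $x$ varies in a Euclidean space $X$ of dimension $n$, the index $\alpha$ labels finitely many subspaces $X^\alpha\subset X$ with $\dim X^\alpha\geq3$, and $x^\alpha$ is the orthogonal projection of $x$ on $X^\alpha$. Each $a_\alpha\not\equiv0$ is a smooth real function on the unit sphere of $X^\alpha$. To recover \eqref{eq:nbody}, give $\R^{dN}$ the scalar product $2\sum m_jx_j\cdot y_j$ and take $X^{ij}=\{x_i=x_j\}^\perp$ whenever $a_{ij}\neq0$. External fields, anisotropic interactions and multi-body forces also fit in \eqref{eq:H}. The equation has the scaling of the free one. Its potential is singular along the collision spaces $(X^\alpha)^\perp$, and the terms $V_\alpha$ do not decay along them.

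We assume the Hardy-type condition
\begin{equation}\label{eq:hardy}
\int_X\big(|\nabla u|^2+V|u|^2\big)\,dx\geq\varepsilon_0\int_X|\nabla u|^2\,dx,\qquad u\in H^1(X),
\end{equation}
for some $\varepsilon_0>0$. It is automatic if all $a_\alpha\geq0$. By Hardy's inequality in each $X^\alpha$, the form on the left is closed on $H^1(X)$, and $H$ denotes the associated self-adjoint operator.

A \emph{cluster space} is a sum $E$ of some of the $X^\alpha$, and $\CC$ is the set of cluster spaces, including $\{0\}$. We write $x^E$ for the projection of $x$ on $E$ and put
\[
V^E=\sum_{X^\alpha\subset E}V_\alpha,\qquad H^E=-\Delta_E+V^E\ \text{ on }L^2(E),\qquad H_E=-\Delta+V^E\ \text{ on }L^2(X).
\]
Translating test functions to infinity along $E^\perp$, one sees that $H_E$ and $H^E$ inherit \eqref{eq:hardy}. For $E\neq\{0\}$, the \emph{spherical hamiltonian} of the cluster is
\[
L^E=-\Delta_{\mathbb S(E)}+V^E
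\]
on the unit sphere $\mathbb S(E)$ of $E$. By \eqref{eq:hardy}, $L^E\geq-\varepsilon_0\Delta_{\mathbb S(E)}-C$. So its spectrum is discrete, and its eigenvalues grow at least like a power of their index. We call $\mu_1(E)$ the lowest one.

Let $\mu_k$ and $\psi_k$ be the eigenvalues and real orthonormal eigenfunctions of $-\Delta_{\mathbb S(X)}+V$, and let $\beta_k=\sqrt{\mu_k+(n-2)^2/4}$. The operator $H$ is an orthogonal sum of radial Bessel operators. As in \cite{CT,FFFP1}, separation of variables gives, for $t>0$,
\begin{equation}\label{eq:rep}
e^{-itH}u_0(x)=\frac{e^{i|x|^2/4t}}{i(2t)^{n/2}}\int_XK\Big(\frac x{\sqrt{2t}},\frac y{\sqrt{2t}}\Big)e^{i|y|^2/4t}u_0(y)\,dy,
\end{equation}
where
\begin{equation}\label{eq:K}
K(x,y)=(|x||y|)^{-\frac{n-2}2}\sum_{k\geq1}i^{-\beta_k}J_{\beta_k}(|x||y|)\,\psi_k\big(\tfrac x{|x|}\big)\psi_k\big(\tfrac y{|y|}\big).
\end{equation}
Thus decay at the free rate $|t|^{-n/2}$ is equivalent to the boundedness of $K$. Fanelli, Felli, Fontelos and Primo introduced this approach to critical potentials. Boundedness of the kernel is known, in particular, for
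\begin{itemize}
\item the Aharonov--Bohm potential, and the potential $a/|x|^2$, $a\geq0$, in $\R^3$ \cite{FFFP1}, and the latter in every dimension $n\geq3$ \cite{Ta};
\item general scaling invariant electromagnetic potentials in the plane, under the condition $\mu_1>0$ \cite{FFFP2};
\item smooth angular potentials with $\mu_1\geq0$ on metric cones whose cross section has conjugate radius larger than $\pi$ \cite{JZ1}. See \cite{JZ3} for the effect of conjugate points.
\end{itemize}
For Strichartz estimates and wave operators with one critical singularity we refer to \cite{BPST,DGZ,JZ2,MSZ}, and for a single cylindrical singularity to \cite{WXZZ}.

In the cases listed above the angular potential is bounded. For three interacting particles it has inverse-square singularities on $\mathbb S(X)$, and for more particles the singular sets intersect. No asymptotic description of $\mu_k,\psi_k$ precise enough to sum \eqref{eq:K} is then available. On the many-body side, Hong \cite{Ho} proved Strichartz estimates for small interactions; see \cite{Zh} for the question of removing smallness. The decay estimates of \cite{RSS} concern charge transfer models, in which the centres move on prescribed trajectories. The recent bounds for Dunkl kernels \cite{CLWW,La} are related to integrable systems on the line. We know of no published $L^1-L^\infty$ estimate for \eqref{eq:nbody} with three mutually interacting particles, even for small couplings.

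Our main result extends the spectral criterion of \cite{FFFP2} to many-body systems.

\begin{Theorem}\label{thm:main}
Let $H$ be given by \eqref{eq:H} and satisfy \eqref{eq:hardy}.
\begin{itemize}
\item[(i)] If $\mu_1(E)>0$ for every cluster space $E\neq\{0\}$, then
\begin{equation}\label{eq:decay}
\big\|e^{-itH}u_0\big\|_{L^\infty}\leq C|t|^{-n/2}\|u_0\|_{L^1}
\end{equation}
for all $t\neq0$ and $u_0\in L^1(X)\cap L^2(X)$, with $C$ depending only on $H$.
\item[(ii)] If $\mu_1(E)<0$ for some $E$, then $e^{-itH}$ is unbounded from $L^1$ to $L^\infty$ for every $t\neq0$.
\end{itemize}
\end{Theorem}

If all $a_\alpha\geq0$, then every $\mu_1(E)$ is positive. On the other hand, in \eqref{eq:nbody} the number $\mu_1(X^{ij})$ has the sign of $a_{ij}$. For that equation we therefore have a complete answer.

\begin{Corollary}\label{cor:nbody}
Let $d\geq3$ and $N\geq2$. If all $a_{ij}\geq0$, the solutions of \eqref{eq:nbody} satisfy
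\[
\|u(t)\|_{L^\infty(\R^{dN})}\leq C|t|^{-dN/2}\|u(0)\|_{L^1(\R^{dN})}.
\]
If \eqref{eq:hardy} holds and some $a_{ij}$ is negative, this estimate is false.
\end{Corollary}

By scaling, no other power of $t$ is possible. All Strichartz estimates, including the endpoint, follow from \eqref{eq:decay} by \cite{KT}. Theorem \ref{thm:main} does not decide the borderline case $\min_E\mu_1(E)=0$. Our method does not cover magnetic interactions or particles in dimension $d\leq2$.

The proof has two parts. In Section \ref{sec:flow} we introduce spaces of superpositions of spreading quadratic phases, on which the free flow behaves as the heat flow does on $L^1$. We show by a compactness argument that $e^{-itH}$ acts on them with an arbitrarily small loss, whatever the size of the couplings. In Section \ref{sec:proof} we remove the loss. We follow the segment from $y$ to $x$, and cut it in the largest gap between the scales at which it enters or leaves the collision regions. There the kernel either gains a power, which beats the loss, or factors into the kernels of two smaller systems. The appendices contain the elliptic estimates that use the positivity of $\mu_1(E)$.

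\section{Mapping properties of many-body flows}\label{sec:flow}

Until the proof of part (ii), and in the appendices, we assume \eqref{eq:hardy} and that $\mu_1(E)>0$ for all $E\in\CC\setminus\{\{0\}\}$. These assumptions pass to $H_E$ and $H^E$. They also pass to $-\Delta+\theta V$, $0<\theta\leq1$, by convexity.

We write $G(t)=e^{-itH}$, $U(t)=e^{it\Delta}$ and $\Omega=\{x:x^\alpha\neq0\text{ for all }\alpha\}$. The pairing $\langle f,g\rangle=\int fg$ is bilinear, and $G(t)$ is symmetric with respect to it. Let $\F$ be the Banach algebra of functions $m(x)=\int e^{i\xi\cdot x}d\nu(\xi)$, normed by the total variation of $\nu$. Its norm is invariant under affine changes of variable and does not increase under restriction to affine subspaces.

For a real symmetric map $\Gamma\geq0$ on $X$, let $U_\Gamma=e^{i\nabla\cdot\Gamma\nabla}$ and let $\underline\Gamma$ be the least eigenvalue of $\Gamma$. For $\sigma\geq0$ and $\ell>0$, we define $\B_\sigma$ as the space of tempered distributions $F$ for which
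\begin{equation}\label{eq:norm}
|F|_{\sigma,\ell}=\inf\Big\{\sum_j\max\big\{1,\ell/\underline{\Gamma_j}\big\}^\sigma\|g_j\|_{L^1}:\ F=\sum_jU_{\Gamma_j}g_j\Big\}
\end{equation}
is finite. For $\sigma=0$ the weight is $1$. We put $|F|_\sigma=|F|_{\sigma,1}$. The norms \eqref{eq:norm} increase with $\sigma$ and $\ell$, and $|F|_\sigma\leq\ell^{-\sigma}|F|_{\sigma,\ell}$ for $\ell\leq1$. Dilations exchange the different values of $\ell$. The main result of this section is the following.

\begin{Lemma}\label{lem:flow}
Let $0<s<\frac12$. Then $G(t)$, $t\geq0$, extends to a bounded operator on $\B_s$, and for every $\ell>0$
\begin{equation}\label{eq:flow}
\sup_{0\leq t\leq\ell}|G(t)F|_{s,\ell}+\frac1\ell\int_0^\ell|G(t)F|_{s+1,\ell}\,dt\leq C_s|F|_{s,\ell}.
\end{equation}
\end{Lemma}

\begin{remark}
Estimate \eqref{eq:flow} has the form of parabolic maximal regularity in interpolation spaces \cite{DG}, and our proof follows the pattern of Simon's proof of the Schauder estimates by scaling \cite{Si}. The use of $\F$ to multiply Schr\"odinger waves comes from Journ\'e, Soffer and Sogge \cite{JSS}. The passage from one cluster to a larger one in Lemma \ref{lem:apriori} is modelled on the Weinberg--van Winter expansion \cite[Section XIII.5]{RS}.
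\end{remark}

\subsection{Proof of Lemma \ref{lem:flow}}

We begin with some direct consequences of \eqref{eq:norm}. Each $\B_\sigma$ is a separable Banach space in which the Schwartz space $\Sch$ is dense. For $z=(v,\xi)\in X\times X$ let $T_zF(x)=e^{i\xi\cdot(x-v/2)}F(x-v)$. Since
\begin{equation}\label{eq:weyl}
U_\Gamma T_{(v,\xi)}=T_{(v+2\Gamma\xi,\,\xi)}U_\Gamma,
\end{equation}
the $T_z$ are isometries for all the norms \eqref{eq:norm}, and they depend strongly continuously on $z$. Hence $|mF|_{\sigma,\ell}\leq\|m\|_\F|F|_{\sigma,\ell}$. Truncation and mollification then show that $\Sch$ is dense in $\B_\sigma\cap L^2$.

For $t\geq0$, $U(t)$ is a contraction which replaces $\Gamma_j$ by $\Gamma_j+t$. So, for $s>0$,
\begin{equation}\label{eq:free}
\int_0^1|U(t)F|_{s+1}\,dt\leq C_s|F|_s.
\end{equation}
For $\Gamma>0$, the kernel of $U_\Gamma$ is $\det(4\pi i\Gamma)^{-1/2}e^{i(x-y)\cdot\Gamma^{-1}(x-y)/4}$. It follows that
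\begin{equation}\label{eq:chirp}
\|U_\Gamma^{-1}F\|_{L^1}=\det(4\pi\Gamma)^{1/2}\big\|e^{-ix\cdot\Gamma^{-1}x/4}F\big\|_\F.
\end{equation}
We also have
\begin{equation}\label{eq:pair}
\|\widehat F\|_{L^\infty}\leq|F|_0,\qquad|\langle F',U(t)F\rangle|\leq(4\pi t)^{-n/2}|F'|_0|F|_0.
\end{equation}
Finally, let $X=E\oplus E^\perp$, and let $\langle\psi,F\rangle_E$ denote the pairing in the variable $x^E$ alone. Then
\begin{equation}\label{eq:tensor}
|F\otimes F'|_0\leq|F|_0|F'|_0,\qquad|\langle\psi,F\rangle_E|_0\leq\|\psi\|_\F|F|_0.
\end{equation}
For the second inequality, a Fourier transform shows that $\langle e^{i\xi\cdot x^E},U_\Gamma g\rangle_E=U_{\Gamma'}g'$, where $\Gamma'$ is the compression of $\Gamma$ to $E^\perp$ and $\|g'\|_{L^1}\leq\|g\|_{L^1}$.

For $W\in C_c^\infty(X^\alpha)$ and $R>0$ we put
\[
W_R(x)=R^{-2}W(x^\alpha/R),\qquad C_W=\big\|e^{-i|x^\alpha|^2/4}W\big\|_\F.
\]
By homogeneity, $V_\alpha=\int_0^\infty W^\alpha_R\,\frac{dR}R$ for some $W^\alpha\in C_c^\infty(X^\alpha)$.

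\begin{Lemma}\label{lem:mult}
If $F\in\B_0$ and $\tau>0$, then $W_RU(\tau)F=U(\tau')\widetilde F$, where
\begin{equation}\label{eq:mult}
\tau'=\frac\tau{1+\tau/R^2},\qquad|\widetilde F|_0\leq C_WR^{-2}(1+\tau/R^2)^{-3/2}|F|_0.
\end{equation}
Consequently,
\begin{align}
|V_\alpha F|_s&\leq C_s|F|_{s+1},&&0\leq s<\tfrac12,\label{eq:V}\\
|W_RF|_{s,\ell}&\leq\frac{C_W}\ell\min\Big\{\frac\ell{R^2},\Big(\frac{R^2}\ell\Big)^{1/4}\Big\}|F|_{s+5/4,\ell},&&0\leq s\leq\tfrac14.\label{eq:W}
\end{align}
\end{Lemma}

\begin{proof}
Consider a single term $U_\Gamma g$ with $\Gamma\geq\tau$. Let $\pi$ be the projection on $X^\alpha$, and define $\Gamma'$ by $\Gamma'^{-1}=\Gamma^{-1}+R^{-2}\pi$. Then $\Gamma'\geq\tau'$. By \eqref{eq:chirp} and the algebra property of $\F$,
\[
\|U_{\Gamma'}^{-1}W_RU_\Gamma g\|_{L^1}\leq C_WR^{-2}\Big(\frac{\det\Gamma'}{\det\Gamma}\Big)^{1/2}\|g\|_{L^1}.
\]
Since $\dim X^\alpha\geq3$, we have $\det\Gamma/\det\Gamma'=\det(I+R^{-2}\pi\Gamma\pi)\geq(1+\tau/R^2)^3$. This proves \eqref{eq:mult}. Taking $\tau=\min\{1,\underline\Gamma\}$, we find
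\[
|W_RU_\Gamma g|_s\leq C_WR^{-2}\tau^{-s}(1+\tau/R^2)^{s-3/2}\|g\|_{L^1}.
\]
Integration against $dR/R$ gives \eqref{eq:V}. The same bound gives \eqref{eq:W} for $\ell=1$, and the general case follows by scaling.
\end{proof}

The next lemma provides a dense set of solutions for which the estimates are known in advance.

\begin{Lemma}\label{lem:good}
If $\phi\in C_c^\infty(\Omega)$, then $G(t)\phi=U(1+t)g_t$ with $\sup_{t\geq0}\|g_t\|_{L^1}<\infty$.
\end{Lemma}

\begin{proof}
Let $\mathcal N=H+|x|^2$, $b=\sqrt{1+4t^2}$ and $\theta=\frac12\arctan2t$. The lens transform, which holds for each radial Bessel operator (cf.\ \cite{FFFP1}), reads
\[
G(t)\phi(x)=b^{-n/2}e^{it|x|^2/b^2}\big(e^{-i\theta\mathcal N}\phi\big)(x/b).
\]
Hence, by \eqref{eq:chirp},
\[
\|g_t\|_{L^1}\leq C\big\|e^{i\omega|x|^2}e^{-i\theta\mathcal N}\phi\big\|_\F,\qquad\omega=\frac{4t-1}{4(1+t)}\in[-\tfrac14,1).
\]
Expand $\phi$ in eigenfunctions of $\mathcal N$. The coefficients decrease faster than any power of the eigenvalue, because $\phi$ is in the domain of every power of $\mathcal N$. The eigenvalues grow at least like a power of their index, by \eqref{eq:hardy}. The claim now follows from Lemma \ref{lem:osc}.
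\end{proof}

The heart of this section is an a priori estimate for the transposed equation.

\begin{Lemma}\label{lem:apriori}
Let $0<s<\frac12$. Let $v$ and $f$ be bounded weak-$*$ measurable functions on $[0,1]$, with values in the duals $\B_s^*$ and $\B_{s+1}^*$. Suppose that, for all $t_0\in[0,1]$ and $F\in\B_s$,
\begin{equation}\label{eq:dual}
\langle F,v(t_0)\rangle=-i\int_0^{1-t_0}\big\{\langle VU(t)F,v(t_0+t)\rangle+\langle U(t)F,f(t_0+t)\rangle\big\}\,dt.
\end{equation}
Then $\sup_t\|v(t)\|_{\B_s^*}\leq C\sup_t\|f(t)\|_{\B_{s+1}^*}$.
\end{Lemma}

\begin{proof}
\emph{Step 1: rescaling.} If the estimate fails, there are solutions with $\sup_t\|v_k\|=1$ and $\sup_t\|f_k\|=\varepsilon_k\to0$. By \eqref{eq:norm} we can find $t_k$, $\Gamma_k$ and $g_k$, with $\|g_k\|_{L^1}\leq1$, such that
\[
\tau_k^s|\langle U_{\Gamma_k}g_k,v_k(t_k)\rangle|\geq\tfrac12,\qquad\tau_k=\min\{1,\underline{\Gamma_k}\}.
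\]
Replace $v_k$ by $\tau_k^sv_k(\tau_kt,\sqrt{\tau_k}x)$ and $f_k$ by $\tau_k^{s+1}f_k(\tau_kt,\sqrt{\tau_k}x)$. We obtain solutions on $[0,\ell_k]$, where $\ell_k=1/\tau_k\geq1$, and we extend them by zero. For $0<\tau\leq2\ell_k$ they satisfy
\begin{equation}\label{eq:vk}
|\langle U(\tau)F,v_k(t)\rangle|\leq C\tau^{-s}|F|_0,\qquad
|\langle U(\tau)F,f_k(t)\rangle|\leq C\varepsilon_k\tau^{-s-1}|F|_0.
\end{equation}
Let $\T=U(1)\B_0$, with norm $|U(1)F|_\T=|F|_0$. A \emph{test sequence} is a bounded sequence $\mathbf F=(F_k)$ in $\T$. The rescaled functions $U_{\Gamma_k}g_k$ form a test sequence. So we reach a contradiction if we prove that
\begin{equation}\label{eq:claim}
\langle F_k,v_k(t_k)\rangle\to0\quad\text{for every test sequence and all }t_k\geq0.
\end{equation}

\emph{Step 2: the induction parameter.} By \eqref{eq:weyl}, the $T_z$ are isometries of $\T$, and $\F$ acts on $\T$ by multiplication. Set
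\[
\Sigma(\mathbf F)=\Big\{z\in X\times X:\ \lim_{\epsilon\to0}\,\sup_k|T_{\epsilon z}F_k-F_k|_\T=0\Big\}.
\]
This is a linear subspace, since $T_{\epsilon z}T_{\epsilon z'}=(1+O(\epsilon^2))T_{\epsilon(z+z')}$. With $\Theta_t(v,\xi)=(v+2t\xi,\xi)$, we have
\begin{equation}\label{eq:sigma}
\Sigma(U(t)\mathbf F)\supset\Theta_t\Sigma(\mathbf F),\qquad
\Sigma(W_R\mathbf F)\supset\Sigma(\mathbf F)+(\{0\}\times X^\alpha)
\end{equation}
for $W\in C_c^\infty(X^\alpha)$. The first inclusion follows from \eqref{eq:weyl}. The second holds because small translations of $W_R$, and small modulations of $W_R$ in $x^\alpha$, are close to $W_R$ in $\F$.

We prove \eqref{eq:claim} by downward induction on the dimension of $\Sigma=\Sigma(\mathbf F)$. Let $E\in\CC$ be the sum of all $X^\alpha$ with $X^\alpha\times X^\alpha\subset\Sigma$. Then $\Sigma=(E\times E)\oplus\Sigma'$, with $\Sigma'\subset E^\perp\times E^\perp$.

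\emph{Step 3: reduction to products.} Average $T_z$ over $z\in E\times E$ against a smooth probability density with small support. The resulting operator moves $F_k$ by an arbitrarily small amount in $\T$, uniformly in $k$. It acts on the variable $x^E$ alone, with a Schwartz kernel. By \eqref{eq:tensor}, we may replace this kernel by a finite sum of products $\phi\otimes\psi$ of Schwartz functions, again with a uniformly small error. So it is enough to prove \eqref{eq:claim} for
\[
F_k=\phi\otimes A_k,\qquad A_k=\langle\psi,F_k^{\rm old}\rangle_E,
\]
where $F_k^{\rm old}$ is the original sequence. Here $\mathbf A=(A_k)$ is a test sequence on $E^\perp$ with $\Sigma(\mathbf A)\supset\Sigma'$. If $E=\{0\}$, we simply take $\phi=1$.

Next multiply $\phi$ by $\prod_{X^\alpha\subset E}(1-\chi_\alpha(x^\alpha/R))$, where $\chi_\alpha\in C_c^\infty(X^\alpha)$ equals $1$ near $0$. By \eqref{eq:mult} and \eqref{eq:vk}, the pairing changes by $O(R^{3-2s})$, uniformly in $k$. We may thus assume that $\phi$ has compact support, disjoint from the singular set of $V^E$.

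\emph{Step 4: the inductive step.} Let $F_k(t)=e^{-itH^E}\phi\otimes U(t)A_k$. By Lemma \ref{lem:good} for $H^E$ and by \eqref{eq:tensor}, $F_k(t)=U(1+t)F_k'(t)$, with $|F_k'(t)|_0\leq C$ uniformly in $k$ and $t$. Moreover,
\[
F_k(t)=U(t)F_k-i\int_0^tU(t-t')V^EF_k(t')\,dt'.
\]
Pair this identity with $Vv_k+f_k$ at time $t_k+t$, and integrate in $t$. Fubini's theorem applies by \eqref{eq:free} and \eqref{eq:V}, and \eqref{eq:dual} gives
\begin{equation}\label{eq:cluster}
\begin{split}
\langle F_k,v_k(t_k)\rangle={}&-i\int_0^\infty\langle F_k(t),f_k(t_k+t)\rangle\,dt\\
&-i\sum_{X^\alpha\not\subset E}\int_0^\infty\!\!\int_0^\infty\langle W^\alpha_RF_k(t),v_k(t_k+t)\rangle\,\frac{dR}R\,dt.
\end{split}
\end{equation}
Only times $t\leq\ell_k$ contribute, so \eqref{eq:vk} applies. The first term is $O(\varepsilon_k)$. By \eqref{eq:mult}, the integrands of the second term are bounded by
\[
CR^{-2}(1+t)^{-s}\big(1+(1+t)/R^2\big)^{s-3/2}.
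\]
This is integrable against $\frac{dR}R\,dt$, because $0<s<\frac12$.

Fix $R$, $t$ and $\alpha$ with $X^\alpha\not\subset E$. Since $e^{-itH^E}\phi$ does not depend on $k$, \eqref{eq:tensor} and \eqref{eq:sigma} give
\[
\Sigma\big((W^\alpha_RF_k(t))_k\big)\supset\Theta_t\Sigma+(\{0\}\times X^\alpha).
\]
The inclusion $\{0\}\times X^\alpha\subset\Theta_t\Sigma$ holds for at most one $t$. Otherwise $(-2t\xi,\xi)\in\Sigma$ for all $\xi\in X^\alpha$ and two values of $t$. This would give $X^\alpha\times X^\alpha\subset\Sigma$, hence $X^\alpha\subset E$. So the dimension has increased for almost every $t$, and the integrand tends to zero by the induction hypothesis. Dominated convergence proves \eqref{eq:claim}. When $\Sigma=X\times X$ the sum in \eqref{eq:cluster} is empty, which starts the induction.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:flow}]
By scaling we take $\ell=1$. By \eqref{eq:free} and \eqref{eq:V}, the operator
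\[
\mathcal Kh(t)=-iV\int_0^tU(t-t')h(t')\,dt'
\]
is bounded on $\mathcal L=L^1([0,1];\B_s)$. Let $\mathcal K^*$ be its transpose. If $u-\mathcal K^*u=g$, then $v=\mathcal K^*u$ solves \eqref{eq:dual} with $f=Vg$. Hence $I-\mathcal K^*$ is bounded below, by Lemma \ref{lem:apriori}. Applying this to $\theta V$, we see that $I-\theta\mathcal K^*$ is bounded below for every $\theta\in[0,1]$. By the method of continuity $I-\mathcal K^*$ is invertible, and so is $I-\mathcal K$.

Let $\phi\in C_c^\infty(\Omega)$. By Lemma \ref{lem:good}, the function $h(t)=-iVG(t)\phi$ belongs to $\mathcal L$. Duhamel's formula
\[
G(t)\phi=U(t)\phi+\int_0^tU(t-t')h(t')\,dt'
\]
shows that $(I-\mathcal K)h=-iVU(\cdot)\phi$. Thus $\|h\|_{\mathcal L}\leq C|\phi|_s$, and the same formula with \eqref{eq:free} gives \eqref{eq:flow} for $\phi$. The cutoffs of Step 3 show that $C_c^\infty(\Omega)$ is dense in $\B_s$ and in $\B_s\cap L^2$. The lemma follows, and the extension agrees with the unitary group on $\B_s\cap L^2$.
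\end{proof}

We deduce a dispersive estimate with an arbitrarily small loss.

\begin{Corollary}\label{cor:flow}
Let $0<s<\frac14$. For $\ell>0$ and $F,F'\in\B_s\cap L^2$,
\begin{align}
|G(\ell)F|_{s+1/4,\ell}&\leq C_s|F|_{s,\ell},\label{eq:smooth}\\
|\langle F',G(1)F\rangle|&\leq C_s|F'|_s|F|_s.\label{eq:bilinear}
\end{align}
\end{Corollary}

\begin{proof}
By \eqref{eq:flow}, there is $t_0\leq\ell$ with $|G(t_0)F|_{s+1/4,\ell}\leq|G(t_0)F|_{s+1,\ell}\leq C|F|_{s,\ell}$. Applying \eqref{eq:flow} with exponent $s+\frac14$ for the remaining time proves \eqref{eq:smooth}. It extends to all $F\in\B_s$.

For \eqref{eq:bilinear} we may assume $F'\in\Sch$. Put $\ell_j=2^{-j}$ and $F_0=F$, and let $0<\delta<1$. Given $F_{j-1}$, apply \eqref{eq:smooth} and separate the terms of \eqref{eq:norm} with $\underline\Gamma\geq\delta\ell_j$ from the others. This gives
\begin{gather*}
G(\ell_j)F_{j-1}=U(\delta\ell_j)D_j+F_j,\\
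|D_j|_0\leq C|F_{j-1}|_{s,\ell_j},\qquad|F_j|_{s,\ell_j}\leq C\delta^{1/4}|F_{j-1}|_{s,\ell_j}.
\end{gather*}
Fix $\delta$ so that $C\delta^{1/4}\leq2^{-n}$. Then $|F_j|_{s,\ell_j}\leq2^{-nj}|F|_s$. Since $\ell_{j-1}=2\ell_j$, symmetry gives
\[
\langle F',G(1)F\rangle=\sum_{j=1}^J\langle G(\ell_j)F',U(\delta\ell_j)D_j\rangle+\langle F',G(\ell_J)F_J\rangle.
\]
By \eqref{eq:pair} and \eqref{eq:flow}, the $j$-th term is at most $C2^{-nj/2}|F'|_s|F|_s$. The last term is at most $C2^{-nJ}\|F'\|_\F|F|_s$, which tends to zero.
\end{proof}

\section{Proof of the main result}\label{sec:proof}

We first prove part (i), by induction on $n$. Let $P_E(x,y)$ be the kernel of $e^{-iH_E}$. It is the product of the kernel of $e^{-iH^E}$ and a free kernel on $E^\perp$. By the induction hypothesis, $P_E$ is bounded whenever $E\neq X$. We may therefore assume that the $X^\alpha$ span $X$. By scaling and complex conjugation, it suffices to bound $P_X(x,y)$ for $x,y\in\Omega$.

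By \eqref{eq:rep} and \eqref{eq:K}, $|P_X(x,y)|$ is invariant under $(x,y)\mapsto(x/\lambda,\lambda y)$. This map shifts each of the numbers
\begin{equation}\label{eq:numbers}
\log|y^\alpha|,\qquad-\log|x^\alpha|
\end{equation}
by $\log\lambda$. Let $\log\Lambda$ be the diameter of the set of these numbers. If $\Lambda$ is bounded, so is $|x||y|$, and Lemma \ref{lem:kernel}(i) applies. So we assume that $\Lambda$ is large. Choose $\lambda$ so that $0$ is the midpoint of a largest gap in the set \eqref{eq:numbers}. Then, with $\eta=(4\,\#\{\alpha\})^{-1}$,
\begin{equation}\label{eq:gap}
|x^\alpha|,|y^\alpha|\in[\Lambda^{-1},\Lambda^{-\eta}]\cup[\Lambda^\eta,\Lambda]\quad\text{for all }\alpha,
\end{equation}
and both signs occur among the numbers \eqref{eq:numbers}.

Fix $s\in(0,\frac14)$, to be chosen at the end. We write $A\lessapprox B$ if $A\leq C\Lambda^{M's}B$. Here $C$ and $M'$ are independent of $x,y$, and $M'$ is also independent of $s$. In particular $\log\Lambda\lessapprox1$.

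We pass to the frame moving along $c(t)=(1-t)y+tx$. If $u$ solves the Schr\"odinger equation with potential $V(t,q)$ and $h(t)$ is affine, then
\begin{equation}\label{eq:galilei}
e^{-ih'\cdot q/2-i|h'|^2t/4}\,u(t,q+h(t))
\end{equation}
solves it with potential $V(t,q+h(t))$. Let $\delta_\kappa(q)=\kappa^{-n}g(q/\kappa)$, where $g\in C_c^\infty(X)$ and $\int g=1$. Let $u$ solve the equation with potential $V^E(q+c(t))$ and $u(0)=\delta_\kappa$, and put $Z_E=\langle\delta_\kappa,u(1)\rangle$. By \eqref{eq:galilei},
\[
|Z_E|=\Big|\iint\delta_\kappa(q')\delta_\kappa(q)e^{i(x-y)\cdot(q-q')/2}P_E(x+q',y+q)\,dq\,dq'\Big|.
\]
Take for $\kappa$ a power of $2$ comparable to $\Lambda^{-M}$, where $M\geq3$ is large and depends only on $H$. Lemma \ref{lem:kernel}(ii) then gives
\begin{equation}\label{eq:ZP}
|Z_E|=|P_E(x,y)|+O(1),\qquad E\in\CC.
\end{equation}
So $Z_E$ is bounded for $E\neq X$, and we must bound $Z_X$.

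We shall modify the evolution in several ways. An \emph{admissible evolution} is obtained by dividing $[0,1]$ into at most ten intervals. On each interval we use a potential $V^E(q+b(t))$, where $E\in\CC$ and the affine function $b$ may depend on the interval. At each endpoint we may multiply by a function $m$ with $\|m\|_\F\leq1$ and $\nabla m\in\F$. We denote by $u(t)$ the forward solution with datum $\delta_\kappa$ at time $0$. We denote by $w(t)$ the solution of the transposed evolution with datum $\delta_\kappa$ at time $1$. The \emph{amplitude} of the evolution is $Z=\langle w(t),u(t)\rangle$. These solutions stay in $H^1$. Hence two evolutions with the same multipliers and with potentials $V_1,V_2$ satisfy
\begin{equation}\label{eq:duh}
Z_1-Z_2=-i\int_0^1\langle w_2(t),(V_1-V_2)(t)\,u_1(t)\rangle\,dt.
\end{equation}

We also divide $[0,1]$ into $O(\log\Lambda)$ \emph{blocks}. These are $[0,\kappa^2]$, the dyadic intervals $[2^{-j-1},2^{-j}]\subset[\kappa^2,\frac12]$, and their reflections about $\frac12$. For $t$ in a block $I$ we put $\rho=\rho(t)=|I|^{1/2}$. Thus $\rho(t)^2$ is comparable to $t(1-t)+\kappa^2$.

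\begin{Lemma}\label{lem:block}
Let $u$ and $w$ belong to two admissible evolutions, possibly different. Then
\begin{equation}\label{eq:point}
|u(t)|_s+|w(t)|_s\lessapprox1,\qquad|\langle w(t),m\,u(t)\rangle|\lessapprox\|m\|_\F.
\end{equation}
Moreover, for every block $I$ and every $R>0$,
\begin{equation}\label{eq:block}
\int_I\sup|\langle w(t),W_R(\cdot+b)\,u(t)\rangle|\,dt\lessapprox\min\big\{\rho^2/R^2,(R/\rho)^{1/2}\big\},
\end{equation}
where the supremum is over $b\in X$ and $W\in C_c^\infty(X^\alpha)$ with $C_W\leq1$.
\end{Lemma}

\begin{proof}
By \eqref{eq:galilei}, on each interval the evolution is $e^{-itH_E}$, composed with operators $T_z$ and a phase. So the results of Section \ref{sec:flow} apply to it, and to its transpose. We have $|\delta_\kappa|_{\sigma,\kappa^2}\leq C_\sigma$, hence $|\delta_\kappa|_s\lessapprox1$. The first bound in \eqref{eq:point} follows from \eqref{eq:flow}.

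By symmetry we may assume $t\leq\frac12$. One of the intervals of the evolution of $w$ meets $[\frac12,1]$ in length at least $\frac1{20}$. Use the rescaled form of \eqref{eq:bilinear} on that interval, and \eqref{eq:flow} on the others. We obtain
\begin{equation}\label{eq:w}
|\langle w(t),F\rangle|\lessapprox|F|_s,
\end{equation}
which gives the second bound in \eqref{eq:point}.

At the left endpoint of $I$ we have $|u|_{s+1/4,\rho^2}\lessapprox1$. For the first block this is the bound on $\delta_\kappa$. For the others, apply \eqref{eq:smooth} on the longest piece of $[0,\rho^2]$, and \eqref{eq:flow} on the remaining pieces. A further use of \eqref{eq:flow}, with exponent $s+\frac14$, gives
\[
\int_I|u(t)|_{s+5/4,\rho^2}\,dt\lessapprox\rho^2.
\]
Now \eqref{eq:block} follows from \eqref{eq:w} and \eqref{eq:W}, because $|F|_s\leq\kappa^{-2s}|F|_{s,\rho^2}$.
\end{proof}

The next lemma says that the amplitude comes from points at distance about $\rho(t)$ from the moving origin. Its proof is a Schr\"odinger version of the Cameron--Martin shift. Fix $\chi\in C_c^\infty(X)$ with $\chi(0)=1$.

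\begin{Lemma}\label{lem:cut}
Consider an admissible evolution with at most five intervals and no multipliers. Let $Z[m]$ be its amplitude when $m$ is inserted at time $t_1$. Let $Z[m,m_0]$ be its amplitude when, in addition, $m_0$ is inserted at time $t_0$. Then, for $L\geq1$,
\[
\big|Z\big[m,\chi(\cdot/L\rho(t_0))\big]-Z[m]\big|\lessapprox L^{-1/2}\big(\|m\|_\F+\rho(t_1)\|\nabla m\|_\F\big).
\]
\end{Lemma}

\begin{proof}
Normalize the last factor to be $1$. By Fourier inversion, it is enough to show that
\[
|Z[m,e^{i\xi\cdot q}]-Z[m]|\lessapprox\delta^{1/2},\qquad\delta=\rho(t_0)|\xi|.
\]
By \eqref{eq:point} we may assume $\delta\leq1$. Put
\[
h(t)=-2\min\{t,t_0\}\,(1-\max\{t,t_0\})\,\xi.
\]
This function vanishes at $0$ and $1$, its derivative jumps by $2\xi$ at $t_0$, and $|h(t)|\leq C\delta\rho(t)$. Apply \eqref{eq:galilei} on $[0,t_0]$ and on $[t_0,1]$. The factor $e^{i\xi\cdot q}$ disappears, at the price of four changes:
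\begin{itemize}
\item the amplitude is multiplied by a phase $1+O(\delta^2)$;
\item each copy of $\delta_\kappa$ is multiplied by some $e^{i\zeta\cdot q}$ with $|\zeta|\leq|\xi|$;
\item $m$ is translated by $h(t_1)$;
\item the potential at time $t$ is translated by $h(t)$.
\end{itemize}
On the support of $\delta_\kappa$, the function $e^{i\zeta\cdot q}-1$ agrees with one of $\F$-norm $O(\kappa|\xi|)=O(\delta)$. Also $\|m(\cdot+h(t_1))-m\|_\F\leq C\delta$. So by \eqref{eq:point} the first three changes cost $\lessapprox\delta$.

For the last change we use \eqref{eq:duh} and $V_\alpha=\int W^\alpha_R\,dR/R$. If $|h|\leq R$, then $W=W^\alpha(\cdot+h^\alpha/R)-W^\alpha$ has $C_W\leq C|h|/R$. Otherwise we estimate the two translates separately. By \eqref{eq:block}, each block contributes
\[
\lessapprox\int_0^\infty\min\Big\{1,\frac{\delta\rho}R\Big\}\min\Big\{\frac{\rho^2}{R^2},\Big(\frac R\rho\Big)^{1/2}\Big\}\frac{dR}R\leq C\delta^{1/2}.
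\]
Summing over the blocks finishes the proof.
\end{proof}

We can now remove the interactions that are far away or are crossed quickly.

\begin{Lemma}\label{lem:off}
Let $1\leq L\leq\Lambda$. Consider two admissible evolutions with the same three intervals, with $b=c$ and no multipliers. Suppose that, whenever $V_\alpha$ is present at time $t$ in exactly one of them,
\begin{equation}\label{eq:far}
(1-t)|y^\alpha|+t|x^\alpha|\geq L^2\sqrt{t(1-t)}.
\end{equation}
Then $|Z_1-Z_2|\lessapprox L^{-1/14}$.
\end{Lemma}

\begin{proof}
By \eqref{eq:point} we may assume that $L$ is large. By \eqref{eq:duh}, it suffices to fix $\alpha$ and a block $I$, and to estimate
\begin{equation}\label{eq:off}
\int_{I'}\int_0^\infty|\langle w_2(t),m_{t,R}\,u_1(t)\rangle|\,\frac{dR}R\,dt,\qquad m_{t,R}=W^\alpha_R(\cdot+c(t)).
\end{equation}
Here $I'$ is the set of $t\in I$ satisfying \eqref{eq:far}. Let $\delta=L^{-1/7}$. By \eqref{eq:block}, the radii outside $[\delta\rho,\rho/\delta]$ contribute $\lessapprox\delta^{1/2}=L^{-1/14}$. From now on $\delta\rho\leq R\leq\rho/\delta$.

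Let $J=\{t\in I':|c^\alpha(t)|\leq C_0L\rho\}$, with $C_0$ a large constant. For $t\in I'\setminus J$ the product $m_{t,R}\,\chi(\cdot/L\rho)$ vanishes. Apply Lemma \ref{lem:cut}, with $t_0=t_1=t$, to the evolution which agrees with the first one before $t$ and with the second one after $t$. We get
\[
|\langle w_2(t),m_{t,R}\,u_1(t)\rangle|\lessapprox L^{-1/2}R^{-2}(1+\rho/R).
\]
These times therefore contribute $\lessapprox L^{-1/2}\delta^{-3}=L^{-1/14}$ to \eqref{eq:off}.

We claim that $|J|\leq C\rho^2/L$. In the first and last blocks $J$ is empty, because there $|c^\alpha(t)|\geq\frac12\Lambda^{-1}$, while $L\rho\leq C\Lambda^{-2}$. In any other block, suppose that $t\in J$. Then
\begin{equation}\label{eq:AB}
\big|(1-t)|y^\alpha|-t|x^\alpha|\big|\leq C_0L\rho.
\end{equation}
Together with \eqref{eq:far}, this shows that $(1-t)|y^\alpha|$ and $t|x^\alpha|$ are both at least $L^2\rho/C$. Hence $|x^\alpha|+|y^\alpha|\geq L^2/(C\rho)$. The affine function in \eqref{eq:AB} has slope $-(|x^\alpha|+|y^\alpha|)$, and the claim follows. By \eqref{eq:point}, the set $J$ contributes $\lessapprox\delta^{-2}/L\leq L^{-1/14}$.
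\end{proof}

We can now bound $Z_X$. Put
\[
\tau=\Lambda^{-\eta},\qquad L=\Lambda^{\eta/4},\qquad r=L\sqrt\tau=\Lambda^{-\eta/4},\qquad\chi_r=\chi(\cdot/r),
\]
and define three cluster spaces:
\[
E_y=\sum_{|y^\alpha|<1}X^\alpha,\qquad E_x=\sum_{|x^\alpha|<1}X^\alpha,\qquad E_0=\sum_{|x^\alpha|,|y^\alpha|<1}X^\alpha.
\]
By \eqref{eq:gap}, the projection of $y$ on $E_y$ is $O(\Lambda^{-\eta})$. So $X^\alpha\subset E_y$ if and only if $|y^\alpha|<1$. The analogous statements hold for $E_x$ and $E_0$.

Again by \eqref{eq:gap}, condition \eqref{eq:far} holds for $t\geq\tau$ if $|x^\alpha|>1$. It holds for $t\leq1-\tau$ if $|y^\alpha|>1$. Lemma \ref{lem:off} therefore lets us replace $V$ by $V^{E_y}$ on $[0,\tau]$, by $V^{E_0}$ on $[\tau,1-\tau]$, and by $V^{E_x}$ on $[1-\tau,1]$. Next we insert $\chi_r$ at the times $\tau$ and $1-\tau$, using Lemma \ref{lem:cut} twice. The result is
\begin{equation}\label{eq:split}
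\Big|Z_X-\iint w(1-\tau,q')\,\mathsf m(q',q)\,u(\tau,q)\,dq\,dq'\Big|\lessapprox\Lambda^{-\eta/56},
\end{equation}
where
\[
\mathsf m(q',q)=\chi_r(q')\,\mathsf P(q',q)\,\chi_r(q),
\]
and $\mathsf P$ is the kernel of the evolution with potential $V^{E_0}(q+c(t))$ from $\tau$ to $1-\tau$. The function $u(\tau)$ involves only $V^{E_y}$, and $w(1-\tau)$ involves only $V^{E_x}$. By \eqref{eq:pair} and \eqref{eq:point}, their Fourier transforms are $\lessapprox1$. Hence, for every $\mathsf m'\in\F(X\times X)$ with compact support,
\begin{equation}\label{eq:middle}
\Big|\iint w(1-\tau,q')\,\mathsf m'(q',q)\,u(\tau,q)\,dq\,dq'\Big|\lessapprox\|\mathsf m'\|_\F.
\end{equation}

\emph{Case 1: $E_0\neq\{0\}$.} Up to linear phases, $\mathsf P$ is the product of two kernels. One is the free kernel on $E_0^\perp$. The other is the kernel of $e^{-i(1-2\tau)H^{E_0}}$, with its arguments shifted by the projections of $c(1-\tau)$ and $c(\tau)$ on $E_0$. These shifts are $O(\Lambda^{-\eta})$, hence $O(r)$. Formula \eqref{eq:rep} and Lemma \ref{lem:kernel}(iii) for $H^{E_0}$ give $\|\mathsf m\|_\F\leq Cr^{2\gamma}$, with $\gamma=\gamma(E_0)>0$. Thus
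\[
|Z_X|\lessapprox\Lambda^{-\eta/56}+\Lambda^{-\eta\gamma/2},
\]
and $Z_X$ is bounded if $s$ is small enough.

\emph{Case 2: $E_0=\{0\}$.} Now $\mathsf P(q',q)=p_\tau e^{i|q-q'|^2/4(1-2\tau)}$, with $p_\tau=(4\pi i(1-2\tau))^{-n/2}$. Therefore
\[
\|\mathsf m-p_\tau\,\chi_r\otimes\chi_r\|_\F\leq Cr^2.
\]
If $s$ is small enough, \eqref{eq:split} and \eqref{eq:middle} give, as $\Lambda\to\infty$,
\begin{equation}\label{eq:factor}
Z_X=p_\tau\,\omega_x\omega_y+o(1),\qquad\omega_y=\langle\chi_r,u(\tau)\rangle,\quad\omega_x=\langle\chi_r,w(1-\tau)\rangle.
\end{equation}
Apply the same argument to $Z_{E_y}$. Every $X^\alpha\subset E_y$ has $|x^\alpha|>1$, so no potential remains after time $\tau$. Hence
\[
Z_{E_y}=p_\tau\,\omega_0\,\omega_y+o(1),\qquad\omega_0=\langle\chi_r,U(\tau)\delta_\kappa\rangle=1+O\big(\tau/r^2+\kappa/r\big)=1+o(1).
\]
In the same way $Z_{E_x}=p_\tau\,\omega_x\,\omega_0+o(1)$.

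Finally, $E_y\neq X$. Otherwise $|y^\alpha|<1<|x^\alpha|$ for all $\alpha$, and all the numbers \eqref{eq:numbers} would be negative. Similarly $E_x\neq X$. By \eqref{eq:ZP} and the induction hypothesis, $Z_{E_y}$ and $Z_{E_x}$ are bounded. So $\omega_y$ and $\omega_x$ are bounded, and so is $Z_X$, by \eqref{eq:factor}.

There are finitely many cluster spaces, so one value of $s$ works in all cases. Together with \eqref{eq:ZP}, this proves part (i).

\smallskip
For part (ii), suppose that $e^{-itH}$ is bounded from $L^1$ to $L^\infty$ for some $t\neq0$. By scaling and conjugation we may take $t=1$. Given $E\in\CC$, choose $v\in E^\perp$ with $v^\alpha\neq0$ whenever $X^\alpha\not\subset E$. For these $\alpha$, as $R\to\infty$, the operators $V_\alpha(\cdot+Rv)$ tend strongly to zero from $H^1$ to $H^{-1}$. This is clear on $C_c^\infty$, and they are uniformly bounded by Hardy's inequality. By \eqref{eq:hardy} and the resolvent identity, the translates of $H$ converge to $H_E$ in the strong resolvent sense.

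Hence $e^{-iH_E}$, and with it $e^{-iH^E}$, has a bounded kernel. Integrate the latter kernel in both angular variables against the first eigenfunction of $L^E$. By \eqref{eq:K}, the function $z^{-\nu}J_\beta(z)$ must be bounded, where $\nu=(\dim E-2)/2$ and $\beta=\sqrt{\nu^2+\mu_1(E)}$. This forces $\beta\geq\nu$, that is, $\mu_1(E)\geq0$. The proof of Theorem \ref{thm:main} is complete. \qed

\appendix

\section{An elliptic lemma}

We first note that the lowest eigenvalue $\mu_1$ of $-\Delta_{\mathbb S(X)}+V$ is positive if the family $\{X^\alpha\}$ is not empty. Indeed, let $E=\sum X^\alpha$. Up to a null set, $\mathbb S(X)$ is foliated by spheres parallel to $E$ of radius at most $1$, so $\mu_1\geq\mu_1(E)$. We put $\gamma=\beta_1-\frac{n-2}2>0$.

The behaviour of solutions at many-particle collisions was studied in \cite{FFT}. What we need is the following bound in $\F$.

\begin{Lemma}\label{lem:elliptic}
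Let $B_r=B(x_0,r)$, let $\chi\in C_c^\infty(B_1)$, and let $Q$ be a smooth square matrix function on $B_2$. Every vector-valued weak solution $\Psi\in H^1(B_2)$ of $(H+Q)\Psi=0$ satisfies
\[
\|\chi\Psi\|_\F\leq C\|\Psi\|_{L^2(B_2)}.
\]
The constant is independent of $x_0$, and uniform when the derivatives of $\chi$ and $Q$ of each order remain bounded.
\end{Lemma}

By scaling, the lemma holds on balls of any radius $r$. The right-hand side is then the $L^2$ average, and the bounds are required of $r^2Q(x_0+r\,\cdot)$.

\begin{proof}
We use induction on the dimension of $E=\sum X^\alpha$. For $E=\{0\}$ the lemma is interior elliptic regularity. Normalize $\|\Psi\|_{L^2(B_2)}=1$.

Translations along $E^\perp$ commute with $H$, and \eqref{eq:hardy} gives Caccioppoli's inequality. Let $\Phi$ be the vector of all derivatives of $\Psi$ along $E^\perp$ of order at most $n+1$. By difference quotients, $\Phi$ is bounded in $H^1(B_{3/2})$. It solves a system of the same type there, with a larger matrix $Q$.

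Let $p\in E^\perp\cap B_{5/4}$. For $r\leq\frac14$, let $A(r)$ be the square root of the average of $|\Phi|^2$ on $B(p,r)$. Let $h$ solve $Hh=0$ in $B(p,r)$, with the boundary values of $\Phi$. By \eqref{eq:hardy} and Poincar\'e's inequality, the $L^2$ average of $\Phi-h$ is at most $Cr^2A(r)$. On the other hand, $h$ is an orthogonal sum of homogeneous functions of $x-p$, of degrees $\beta_k-\frac{n-2}2\geq\gamma$. Hence
\[
A(r/2)\leq(2^{-\gamma}+Cr^2)A(r),\qquad\text{and so}\qquad A(r)\leq Cr^\gamma.
\]

There is $\delta>0$ with the following property. For any $p$ with $p^E\neq0$, the spaces $X^\alpha$ with $|p^\alpha|<\delta|p^E|$ span a cluster space $E'\neq E$. Let $p\in B_1$ and $r=\delta'\min\{1,|p^E|\}$, with $\delta'$ small. On $B(p,2r)$ the potential $V-V^{E'}$ can be absorbed in $Q$. The induction hypothesis for $H_{E'}$ and the bound on $A$ give
\begin{equation}\label{eq:local}
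\|\chi_p\Phi\|_\F\leq C\min\{1,|p^E|\}^\gamma
\end{equation}
for every bump function $\chi_p$ adapted to $B(p,r)$.

Take a dyadic partition of unity $\sum_{j\geq0}\vartheta_j(x^E)=1$. Here $\vartheta_0$ is supported in $|x^E|\geq\frac12$, and $\vartheta_j$, $j\geq1$, is supported where $|x^E|$ is comparable to $2^{-j}$. For fixed $x'\in E^\perp$, the slice of the support of $\vartheta_j\chi$ is covered by a bounded number of the balls $B(p,r)$. Restricting \eqref{eq:local} to this slice gives
\[
\big\|\partial_{x'}^k(\vartheta_j\chi\Psi)(\cdot,x')\big\|_{\F(E)}\leq C2^{-j\gamma},\qquad|k|\leq n+1.
\]
Integration by parts in $x'$ shows that, for compactly supported $g$,
\[
\|g\|_{\F(X)}\leq C\sum_{|k|\leq n+1}\int_{E^\perp}\|\partial_{x'}^kg(\cdot,x')\|_{\F(E)}\,dx'.
\]
Thus $\|\vartheta_j\chi\Psi\|_\F\leq C2^{-j\gamma}$, and we sum over $j$.
\end{proof}

\section{Bounds for the kernel and for the eigenfunctions}

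In this appendix $M$ denotes a constant that depends only on $H$.

\begin{Lemma}\label{lem:kernel}
Suppose that the family $\{X^\alpha\}$ is not empty. The series \eqref{eq:K} converges locally uniformly, and the following bounds hold.
\begin{itemize}
\item[(i)] $|K(x,y)|\leq C(|x||y|)^\gamma(1+|x||y|)^M$.
\item[(ii)] If $\Lambda\geq1$, $|x|,|y|\leq\Lambda$ and $|x^\alpha|,|y^\alpha|\geq\Lambda^{-1}$ for all $\alpha$, then $|\nabla K(x,y)|\leq C\Lambda^M$.
\item[(iii)] If $\chi\in C_c^\infty(X\times X)$ and $r\leq1$, then $\|\chi(\cdot/r)K\|_\F\leq C_\chi r^{2\gamma}$.
\end{itemize}
\end{Lemma}

\begin{proof}
The function $\psi_k(x/|x|)$ solves $(H-\mu_k|x|^{-2})\Psi=0$ away from the origin. Lemma \ref{lem:elliptic}, on balls of radius comparable to $(1+\mu_k)^{-1/2}$, gives $\|\psi_k\|_{L^\infty}\leq C(1+\mu_k)^{n/4}$. Combine this with the growth of $\mu_k$ and the bound
\[
|J_\beta(z)|\leq\min\big\{1,(z/2)^\beta/\Gamma(\beta+1)\big\}.
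\]
Locally uniform convergence and (i) follow.

Each term of \eqref{eq:K} belongs to $H^1_{\rm loc}(X\times X)$ and solves
\begin{equation}\label{eq:Keq}
\big(H_x+H_y-|x|^2-|y|^2\big)K=0.
\end{equation}
By Caccioppoli's inequality, the same is true of the sum. Part (ii) follows from (i) and the interior gradient estimate for \eqref{eq:Keq}, on a ball of radius comparable to $\Lambda^{-1}$.

The operator $H_x+H_y$ on $X\times X$ is again of the form \eqref{eq:H} and satisfies \eqref{eq:hardy}. Its cluster spaces are the products $E\times E'$. Their spherical hamiltonians are positive definite, by the foliation argument of Appendix A. So Lemma \ref{lem:elliptic} applies to \eqref{eq:Keq} on balls of radius comparable to $r$. Together with (i), it gives (iii).
\end{proof}

\begin{Lemma}\label{lem:osc}
Let $e$ be an $L^2$-normalized eigenfunction of $H+|x|^2$, with eigenvalue $\lambda$. Then
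\[
\|e^{i\omega|x|^2}e\|_\F\leq C(1+\lambda)^M\qquad\text{for }|\omega|\leq1.
\]
\end{Lemma}

\begin{proof}
Test the equation with $g^2\bar e$, where $g$ is real, bounded and Lipschitz. Since $H\geq0$,
\[
\int|x|^2g^2|e|^2\leq\int\big(\lambda g^2+|\nabla g|^2\big)|e|^2.
\]
Taking for $g$ truncations of $(1+|x|)^k$, we obtain by induction
\[
\big\|(1+|x|)^ke\big\|_{L^2}\leq C_k(1+\lambda)^{k/2}\qquad\text{for all }k.
\]
Take a partition of unity $\{\chi_p\}$ adapted to balls $B(p,r_p)$, with $r_p=(1+\lambda+|p|^2)^{-1/2}$ and bounded overlap. The rescaled Lemma \ref{lem:elliptic}, with $Q=|x|^2-\lambda$, gives
\[
\|\chi_pe\|_\F\leq Cr_p^{-n/2}\|e\|_{L^2(B(p,2r_p))}.
\]
On each ball, $e^{i\omega|x|^2}$ is a linear phase times $e^{i\omega|x-p|^2}$. So it agrees there with a function of bounded $\F$-norm. The number of balls in $\{|x|\leq j\}$ is polynomial in $j$ and $\lambda$. We sum over $p$, using the moment bound with $k$ large.
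\end{proof}

\end{document}
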